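# In high dimensions the unit sphere encloses the least volume among connected hypersurfaces of curvature at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bolan and Qiu showed that a sphere in $\mathbb R^3$ with principal curvatures in $[-1,1]$ can enclose less volume than the unit ball. We prove that the answer reverses in high dimensions. For $n\ge 65000$, the unit sphere is the unique closed connected hypersurface in $\mathbb R^n$ with these curvature bounds that encloses the least volume. In every dimension, the enclosed volume is at least $1/2000$ of that of the unit ball. In $\mathbb R^4$ the ball is not the minimizer.

## 1. Introduction

Call a bounded connected open set $\Omega\subset\mathbb R^n$ *admissible* if its boundary is smooth and has all principal curvatures in $[-1,1]$. Let $\omega_n$ be the volume of the unit ball.

**Problem.** If $\Omega$ is admissible and $\partial\Omega$ is connected, must $|\Omega|\ge\omega_n$?

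Some assumption on $\partial\Omega$ is needed, because a thin spherical shell has arbitrarily small volume. Burago and Petrunin asked this question for topological spheres in $\mathbb R^3$.

### Previous results

* For $n=2$ the answer is yes, by Pestov and Ionin [PI].
* For $n=3$ the answer is no. Petrunin and Matveev found examples of genus two (see [Bo, Q1]). Bolan [Bo] and Qiu [Q2] found examples bounded by spheres.
* The answer is yes for star-shaped domains [PP], and for spheres in $\mathbb R^3$ lying in an open ball of radius 2 [Q1].
* Pankrashkin and Popoff [PP] asked the question with a bound on the mean curvature only. In that form it was refuted in [FNT].
* Lagunov [La] (see also [Ho]) proved that in every dimension $\Omega$ contains a ball of radius
$$r_0=2/\sqrt3-1=0.1547\ldots,$$
and that this radius is optimal. Hence $|\Omega|\ge r_0^n\,\omega_n$.

To my knowledge, Lagunov's exponentially small bound was the best general one, and the problem was open for every $n\ge4$.

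### New results

**Theorem A.** Let $n\geq3$, and let $\Omega\subset\mathbb R^n$ be admissible with connected boundary.

1. $|\Omega|\ge\omega_n/2000$.
2. If $n\ge65000$, then either $\Omega$ contains an open unit ball, or
$$|\Omega|\ge\frac{\omega_{n-1}}{101}\ge\frac{\sqrt n}{254}\,\omega_n>\omega_n .$$
In particular $|\Omega|\ge\omega_n$, with equality only for a unit ball.

Part 2 applies to topological spheres, so the Burago–Petrunin question has an affirmative answer in these dimensions. If we allow disconnected boundaries, excluding only the case of two components, we obtain the exact order of magnitude.

**Theorem B.** Let $m_n$ be the infimum of the volumes of admissible domains in $\mathbb R^n$ that contain no open unit ball and whose number of boundary components is not 2. There is an absolute constant $c_0>0$ such that, for all $n\ge3$,
$$c_0\,\omega_{n-1}\le m_n\le2\,\omega_{n-1}.$$

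**Theorem C.** There is an admissible domain in $\mathbb R^4$ with connected boundary and volume less than $\omega_4$.

The dimensions $5\le n<65000$ remain open, and I do not expect the threshold to be close to optimal. The boundary in Theorem C is not claimed to be a sphere.

### Method

The principle behind [Q2], which goes back to Lagunov's fishbowl, is that a wall with two sheets costs no volume. The volume lives on the *belt* where three sheets come together. In [Q2] this principle produces a small body. We use it to prove lower bounds.

We show that the belt has bounded curvature in a weak sense. Consequently, the normal rays of its convex hull hit a set of controlled area on $\partial\Omega$, at points where the wall is thick. This area may be exponentially smaller than that of the unit sphere. However, the wall can only thin out at a bounded rate, while an isoperimetric inequality forces neighbourhoods of the hit set to grow exponentially. The growth wins by an angular margin of $1/100$.

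### Notation

We write $|\cdot|$ for volume or area, and put $k=n-2\ge1$. Let $W_j=\int_0^{\pi/2}\cos^j s\,ds$. We use the standard relations
$$|S^{n-1}|=2W_k|S^k|,\qquad \omega_n=2W_n\,\omega_{n-1},\qquad \sqrt{\frac{\pi}{2(j+1)}}\le W_j\le\sqrt{\frac{\pi}{2j}}. \tag{1}$$

## 2. The belt

In Sections 2–4, $\Omega$ is admissible, contains no open unit ball, and does not have exactly two boundary components.

Let $\Sigma=\partial\Omega$, let $\nu$ be the outward unit normal, and let $S=d\nu$, so $\|S\|\le1$. On $\overline\Omega$ put $d=\operatorname{dist}(\cdot,\Sigma)$. Then $\max d<1$.

The map $E(x,t)=x-t\nu(x)$ is a local diffeomorphism on $\Sigma\times(-1,1)$, with Jacobian $\det(I-tS)$. Each local inverse makes $t$ a smooth function on an open subset of $\mathbb R^n$, with
$$\nabla t=-\nu,\qquad D^2t=-A,\qquad -\frac1{1+t}\,I\le A\le\frac1{1-t}\,I. \tag{2}$$
Here $A=S(I-tS)^{-1}$ on $\nu^\perp$, and $A\nu=0$.

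Let $c(x)\in(0,1)$ be the radius of the largest ball in $\Omega$ tangent to $\Sigma$ at $x$. The cut locus is $C=\{E(x,c(x)):x\in\Sigma\}$. No cut point is focal, so the following standard facts hold.

* The function $c$ is continuous. The set $C$ is compact and null, and consists of the points of $\Omega$ with more than one nearest point on $\Sigma$.
* $E$ maps $\{0\le t<c(x)\}$ diffeomorphically onto $\overline\Omega\setminus C$.
* Each $p\in\Omega$ has finitely many nearest points. Near $p$ we have $d=\min_i d_i$, where the $d_i$ are the corresponding local functions $t$. The nearest points of a nearby point correspond to the indices attaining this minimum.

The *belt* is the compact set $J\subset C$ of points with at least three nearest points.

The next two lemmas are essentially Lagunov's; see also [AB, Ho]. We include proofs.

**Lemma 1.** Suppose $p\in\Omega$ has distinct nearest points $x_1,x_2$ at distance $r$, with normals $\nu_1,\nu_2$. Then
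$$1-\nu_1\cdot\nu_2\geq\frac{2}{(1+r)^2}.$$

*Proof.* For $y\in\mathbb R^n$, the function $\frac12|x-y|^2$ on $\Sigma$ has Hessian $I-((x-y)\cdot\nu)S$. This is positive definite on $\Sigma\cap B(y,1)$. By the downward gradient flow, each component of $\Sigma\cap B(y,\rho)$ with $\rho\le1$ contains exactly one critical point.

Thus the components of $\Sigma\cap B(y,1)$, which we call *sheets*, correspond to the points $(x,t)\in E^{-1}(y)$. The point $x$ is the point of its sheet nearest to $y$, and the sheet meets $B(y,\rho)$ in a connected set whenever $|t|<\rho\le1$. Each sheet divides $B(y,1)$ into an outer side, into which $\nu$ points, and an inner side. Say that two distinct sheets *face* each other if each lies on the inner side of the other. We need two observations.

(i) *Facing sheets satisfy $t_1+t_2>0$.* Otherwise, after relabelling, $t_2\le-|t_1|$. The closed ball of radius $|t_2|$ about $y$ then lies in the closure of the outer side of sheet 2 and meets sheet 1, a contradiction.

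(ii) *Facing is locally constant when $y$ and its two preimages move continuously.* Fix $\rho$ with $|t_1|,|t_2|<\rho<1$. For $y'$ near $y$ there is $\rho'<1$ with $B(y,\rho)\subset B(y',\rho')\subset B(y,1)$. By the connectedness noted above, corresponding sheets at $y$ and $y'$ have the same intersection with $B(y,\rho)$. These intersections determine whether the sheets face each other.

Now put $z_i=p+(1+r)\nu_i$. We must show $|z_1-z_2|\ge2$, so suppose not. The two sheets at $p$ face each other, since $B(p,r)$ lies on the inner side of both and touches both. Move $y$ along the segment from $p$ to $(z_1+z_2)/2$, and lift this path through $E$ starting from $(x_1,r)$ and $(x_2,r)$. The lifts remain distinct and facing for as long as they exist.

By (2), the function $\frac12(1+t_i)^2$ has Hessian at most $I$. At $p$ it has the same value and gradient as $\frac12|y-z_i|^2$. Hence, along the segment,
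$$1+t_i\le|y-z_i|\le1+r.$$
Together with (i), this keeps both lifts in the compact set $\Sigma\times[-r,r]$, so they exist on the whole segment. At its end both $t_i$ are negative, contradicting (i). ∎

**Lemma 2.** The belt $J$ is nonempty, and $d\ge r_0$ on $J$.

*Proof.* Suppose $J$ is empty. Then $C$ is locally the smooth hypersurface $\{d_1=d_2\}$, with normal $\nu_1-\nu_2$. It is compact, and it is connected because it is a retract of $\overline\Omega$. Hence $C$ is two-sided, and its unit normal bundle has two components. The map
$$x_1\longmapsto\Big(E(x_1,c(x_1)),\ \frac{\nu_1-\nu_2}{|\nu_1-\nu_2|}\Big)$$
is a homeomorphism from $\Sigma$ onto this bundle. So $\Sigma$ has two components, which we excluded.

Among any three unit vectors, two have inner product at least $-1/2$. Lemma 1 therefore gives $(1+d)^2\ge4/3$ on $J$. ∎

## 3. How fast a wall can thin out

We measure the thickness of the wall at $x\in\Sigma$ by the angle
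$$\alpha(x)=\arccos\frac1{1+c(x)}\in(0,\pi/3).$$
For $y\in\overline\Omega$, put $\alpha(y)=\alpha(x)$, where $x$ is any nearest point. If there are several, they all have $c(x)=d(y)$. So $\alpha$ is well defined and continuous on $\overline\Omega$. By Lemma 2, $\alpha\ge\pi/6$ on $J$.

**Lemma 3.** The function $\alpha$ is 1-Lipschitz for the intrinsic metric on each component of $\Sigma$. Moreover, the map
$$F:\overline\Omega\to\mathbb C,\qquad F=(1+d)\,e^{i\alpha},$$
satisfies $|F(y)-F(y')|\le|y-y'|$ whenever the open segment from $y$ to $y'$ lies in $\Omega$.

*Proof.* Fix $x\in\Sigma$ and write $c=c(x)$ and $\nu=\nu(x)$. Let $x'$ be another nearest point of $x-c\nu$, with normal $\nu'$, and let $\gamma$ be the angle between $\nu$ and $\nu'$. Then $x-x'=c(\nu-\nu')$.

No open ball in $\Omega$ contains $x'$. So for $u\in\Sigma$ near $x$,
$$c(u)\le\bar c(u):=\frac{|u-x'|^2}{2(u-x')\cdot\nu(u)},$$
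with equality at $u=x$. Differentiating at $x$ in a tangent direction $e$ gives
$$D\bar c(e)=-\frac{\nu'\cdot(I-cS)e}{1-\cos\gamma}.$$
Lemma 1 says that $\sin(\gamma/2)\ge\cos\alpha$. Hence
$$|D\bar c(e)|\le\cot(\gamma/2)\,|(I-cS)e|\le\tan\alpha\,|(I-cS)e|.$$
Thus $\bar\alpha=\arccos\frac1{1+\bar c}$ is a smooth upper barrier for $\alpha$ at $x$, and
$$|D\bar\alpha(e)|\le\frac{|(I-cS)e|}{1+c}\le\frac{|(I-tS)e|}{1+t}\qquad(0\le t\le c). \tag{3}$$
The second inequality holds because $(1-t\kappa)/(1+t)$ is positive and nonincreasing in $t\in[0,1)$ when $|\kappa|\le1$.

Taking $t=0$, the upper Dini derivative of $\alpha$ along any unit-speed curve in $\Sigma$ is at most 1 everywhere. So $\alpha$ is 1-Lipschitz. Wherever $\alpha$ is differentiable, its derivative equals that of the barrier and so satisfies (3).

In the coordinates $(x,t)$ on $\Omega\setminus C$, a tangent vector $(e,\tau)$ has squared length $|(I-tS)e|^2+\tau^2$. Its image under $DF$ has squared length $(1+t)^2|D\alpha(e)|^2+\tau^2$. By (3), $F$ is locally 1-Lipschitz on $\Omega\setminus C$.

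On $C$ we have $F=1+i\sqrt{d^2+2d}$. This is Lipschitz, since $d$ is bounded away from zero on $C$. As $F$ is continuous, it is therefore Lipschitz on every closed segment in $\Omega$. If the segment meets $C$ in a set of length zero, the Lipschitz constant is at most 1. By Fubini's theorem this applies to almost every small translate of a given segment. Continuity of $F$ finishes the proof. ∎

## 4. Rays from the convex hull of the belt

Put
$$R(r)=\frac{1-r}{1+r}.$$
The belt may be singular. The next lemma says that it nevertheless behaves like a closed submanifold of codimension two with curvature at most $1/R(d)$.

**Lemma 4.** Let $p\in J$ and $r=d(p)$. Let $\varphi$ be smooth near $p$, with $|\nabla\varphi(p)|=1$, and suppose $\varphi|_J$ has a local maximum at $p$. Then there is an $(n-2)$-dimensional subspace of $\nabla\varphi(p)^\perp$ on which $D^2\varphi(p)\le I/R(r)$.

*Proof.* After subtracting $|y-p|^4$, we may assume that the maximum is strict. Write $d=\min_i d_i$ near $p$, where all $d_i(p)=r$. Let
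$$\Psi(u_1,u_2,u_3)=\sum_{i<j}(u_i-u_j)^2,$$
and let $\psi(y)$ be the value of $\Psi$ on the three smallest of the numbers $d_i(y)$. The function $\psi$ is continuous and nonnegative, and vanishes exactly on $J$. So maximum points $p_N$ of $\varphi-N\psi$, on a small closed ball about $p$, converge to $p$ as $N\to\infty$.

If $\psi(p_N)=0$, then $\psi(y)=O(|y-p_N|^2)$, which forces $\nabla\varphi(p_N)=0$. Hence $\psi(p_N)>0$ for large $N$. Relabel so that $d_1\le d_2\le d_3\le\cdots$ at $p_N$. Then $d_1(p_N)<d_3(p_N)$.

We claim that $\psi\le\Psi(d_1,d_2,d_3)$ near $p_N$. Indices with $d_i(p_N)<d_3(p_N)$ remain among the three smallest. The other entries of $(d_1,d_2,d_3)$ can, up to order, only be replaced by smaller values close to $d_3(p_N)$. Such values exceed the mean of the triple, so $\Psi$ is increasing in those entries. This proves the claim.

Therefore the smooth function $\varphi-N\Psi(d_1,d_2,d_3)$ has a local maximum at $p_N$. At that point put $a_i=-N\partial_i\Psi$, $\nu_i=-\nabla d_i$ and $A_i=-D^2d_i$. Then
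$$a_1+a_2+a_3=0,\qquad\nabla\varphi=\sum_{i=1}^3a_i\nu_i .$$
The subspace $L_N=\{e:\nu_1\cdot e=\nu_2\cdot e=\nu_3\cdot e\}$ has dimension at least $n-2$ and is orthogonal to $\nabla\varphi$. The Hessian of $\Psi$ annihilates $(1,1,1)$. So on $L_N$ the second-order condition and (2) give
$$D^2\varphi\le\sum_{i=1}^3a_iA_i\le a\Big(\frac1{1-r}+\frac1{1+r}+o(1)\Big)I,\qquad a:=\frac12\sum_{i=1}^3|a_i|.$$

One coefficient $a_j$ has absolute value $a$, and the other two have the opposite sign or vanish. By Lemma 1 at $p$,
$$1+o(1)\ge|\nabla\varphi\cdot\nu_j|=\sum_{i\ne j}|a_i|(1-\nu_i\cdot\nu_j)\ge a\Big(\frac2{(1+r)^2}-o(1)\Big).$$
Hence $D^2\varphi\le\big(\frac{1+r}{1-r}+o(1)\big)I$ on $L_N$. Pass to a convergent subsequence of subspaces. ∎

Let $K$ be the convex hull of $J$, and let $h$ be its support function. By Alexandrov's theorem, $h$ is twice differentiable at each point of a Borel set $G\subset S^{n-1}$ of full measure.

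For $v\in G$, the point $p(v)=\nabla h(v)$ is the unique maximizer of $v\cdot y$ on $K$, so it lies in $J$. Put $r(v)=d(p(v))$. Let $0\le R_1\le\dots\le R_{n-1}$ be the eigenvalues of $D^2h(v)$ on $v^\perp$. We claim that
$$R_2\ge R(r(v)). \tag{4}$$

To see this, write $p=p(v)$ and $Q=D^2h(v)|_{v^\perp}+\eta I$, where $\eta>0$. For $y\in K$ and small $w\perp v$, the Taylor expansion of $h$ gives
$$(y-p)\cdot(v+w)\le\tfrac12\,w\cdot Qw.$$
Let $P$ be the orthogonal projection onto $v^\perp$, and choose $w=Q^{-1}P(y-p)$. For $y\in K$ near $p$ we get
$$\varphi(y):=v\cdot(y-p)+\tfrac12P(y-p)\cdot Q^{-1}P(y-p)\le0=\varphi(p).$$
By Lemma 4, $Q^{-1}\le I/R(r(v))$ on a hyperplane of $v^\perp$. Thus $R_2+\eta\ge R(r(v))$, and (4) follows.

Follow the ray from $p(v)$ in direction $v$ until it first hits $\Sigma$, at the point
$$x(v)=p(v)+t(v)v.$$
Then $t(v)\ge r(v)\ge r_0$. Put
$$\varrho(v)=R(r(v))+t(v).$$

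**Lemma 5.** We have
$$|\Omega|\ge\frac1n\int_G t^2\varrho^k\,dv. \tag{5}$$
For every Borel function $w\ge0$ on $\Sigma$,
$$\int_\Sigma w\ge\int_G w(x(v))\,t\,\varrho^k\,dv. \tag{6}$$

*Proof.* For $s>0$ let $K_s$ be the closed $s$-neighbourhood of $K$. The map $v\mapsto p(v)+sv$ sends $G$ injectively into $\partial K_s$. By (4), its Jacobian is
$$\prod_{i=1}^{n-1}(R_i+s)\ge s\,(R(r(v))+s)^k. \tag{7}$$
The area and coarea formulas give
$$|\Omega|\ge\int_G\int_0^{t(v)}s\,(R(r(v))+s)^k\,ds\,dv.$$
Since $R(r(v))+s\ge\varrho s/t$ for $s\le t$, we obtain (5).

It suffices to prove (6) for the indicator function of a Borel set $Z\subset\Sigma$. Note that $t(v)=\operatorname{dist}(x(v),K)$. Nearest-point projection onto $K_s$ is 1-Lipschitz, and it sends $x(v)$ to $p(v)+sv$ when $t(v)\ge s$. Apply this projection and (7) to each slice
$$Z\cap\{s\le\operatorname{dist}(\cdot,K)<s+\varepsilon\},\qquad s=\varepsilon,2\varepsilon,\dots$$
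Summing the resulting area bounds and letting $\varepsilon\to0$ gives (6). ∎

From now on,
$$\delta=1/100.$$

**Lemma 6.** Let $v\in G$ and $\alpha=\alpha(x(v))$.

1. $\varrho(v)\ge1.0006\cos(\alpha-\delta)$.
2. If $\alpha<0.3$, then $t(v)>0.28$ and $\varrho(v)>1.01$.

*Proof.* Let $b=\alpha(p(v))\in[\pi/6,\pi/3)$. Then $1+r=\sec b$ and $R(r)=2\cos b-1$. Lemma 3 gives
$$t\ge|e^{ib}\sec b-e^{i\alpha}|. \tag{8}$$

Multiply the difference in (8) by $e^{-i\theta}$, where $\theta=2b-0.12$, and take the real part. This gives
$$t\ge\cos0.12+\tan b\,\sin0.12-\cos(\theta-\alpha).$$
Also $\cos(\theta-\alpha)+\cos(\alpha-\delta)\le2\cos\frac{\theta-\delta}2=2\cos(b-0.065)$. Hence $\varrho-\cos(\alpha-\delta)\ge f(b)$, where
$$f(b)=2\cos b-1+\cos0.12+\tan b\,\sin0.12-2\cos(b-0.065).$$
On $[\pi/6,\pi/3]$ we have $f'\ge\frac43\sin0.12-0.13>0$. Rounding each term in the unfavourable direction,
$$f(\pi/6)>0.732050+0.992808+0.069115-1.793348>0.0006.$$
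This proves part 1.

Taking imaginary parts in (8) gives $t\ge\tan b-\sin\alpha$. The function $2\cos b+\tan b$ is increasing, because $\sec^2b\ge1+\sin^2b\ge2\sin b$. So for $\alpha<0.3$,
$$t\ge\tfrac1{\sqrt3}-\sin0.3>0.28,\qquad\varrho\ge\sqrt3-1+\tfrac1{\sqrt3}-\sin0.3>1.01.\qquad∎$$

## 5. Isoperimetry on a hypersurface of bounded curvature

In this section $\Gamma\subset\mathbb R^n$ is any smooth closed connected embedded hypersurface with principal curvatures in $[-1,1]$. We write $\nu$ for its outward normal and $S=d\nu$.

We use the following theorem of Almgren [Al]; see [Sa] for another proof.

> Suppose a nonzero, compactly supported integral $k$-varifold in $\mathbb R^n$, with weight measure $m$, has first variation at most $H\int|X|\,dm$ in absolute value on every smooth vector field $X$. Then its mass is at least $(k/H)^k|S^k|$.

Our comparison space is a half-infinite unit cylinder capped by a hemisphere. The ball of radius $s$ about its pole has area
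$$V(s)=|S^k|\int_0^s\sin^k\big(\min(u,\pi/2)\big)\,du.$$
Thus $V$ is convex and $V(\pi/2)=|S^{n-1}|/2$. Define $\mathcal I$ by $\mathcal I(V(s))=V'(s)$. Then $\mathcal I(0)=0$ and
$$\mathcal I'(V(s))=k\cot\big(\min(s,\pi/2)\big).$$
So $\mathcal I$ is concave, and $V'/V$ is nonincreasing.

The next proof follows the familiar strategy of bounding the mean curvature of an isoperimetric minimizer, as in [Al, Kl].

**Lemma 7.** Let $A\subset\Gamma$ be closed and nonempty, with $|A|\ge\mu V(a)$ for some $a\ge0$ and $0<\mu\le1$. Then its closed intrinsic $s$-neighbourhood $A_s$ satisfies
$$|A_s|\ge\min\big(\mu V(a+s),\ |\Gamma|/2\big).$$

*Proof.* We first show that every set $U\subset\Gamma$ of finite perimeter satisfies
$$\operatorname{Per}(U)\ge\mathcal I\big(\min(|U|,|\Gamma\setminus U|)\big). \tag{9}$$
By compactness and lower semicontinuity, some $U$ minimizes the left side minus the right side. Suppose the minimum is negative. Then $\min(|U|,|\Gamma\setminus U|)=V(s_0)$ for some $s_0>0$. Since $\Gamma$ is connected, $\operatorname{Per}(U)>0$.

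Put $\theta=\min(s_0,\pi/2)$. Let $\partial^*U$ be the reduced boundary of $U$, and let $\xi$ be its unit normal in $\Gamma$. For each smooth vector field $Y$ tangent to $\Gamma$, minimality under the flows of $\pm Y$ gives
$$\Big|\int_{\partial^*U}\operatorname{div}_{\partial^*U}Y\Big|\le k\cot\theta\,\Big|\int_{\partial^*U}Y\cdot\xi\Big|.$$
An ambient field decomposes along $\Gamma$ as $X=Y+(X\cdot\nu)\nu$. The divergence of the second term along $\partial^*U$ is $X\cdot\nu$ times the trace of $S$ on a $k$-plane. Therefore
$$\Big|\int_{\partial^*U}\operatorname{div}_{\partial^*U}X\Big|\le k\int_{\partial^*U}\big(\cot\theta\,|X\cdot\xi|+|X\cdot\nu|\big)\le\frac k{\sin\theta}\int_{\partial^*U}|X|.$$
Almgren's theorem gives $\operatorname{Per}(U)\ge|S^k|\sin^k\theta=\mathcal I(V(s_0))$. This contradiction proves (9).

By (9) and the coarea formula, the nondecreasing function $s\mapsto V^{-1}(|A_s|)$ has derivative at least 1 almost everywhere, as long as $|A_s|\le|\Gamma|/2$. Choose $a'\le a$ with $V(a')=\mu V(a)$. Then $|A_s|\ge\min(V(a'+s),|\Gamma|/2)$. Finally, $V(a'+s)\ge\mu V(a+s)$ because $V'/V$ is nonincreasing. ∎

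**Lemma 8.** We always have $|\Gamma|\ge2V(\pi/2)$. If $\Gamma$ lies in no open ball of radius 2, then $|\Gamma|\ge2V(\pi/2+0.4)$.

*Proof.* The Gauss map is surjective and 1-Lipschitz, which gives the first claim.

In the second case, Jung's theorem shows that the Euclidean diameter $D$ of $\Gamma$ is at least $2\sqrt2>2.8$. Join the ends of a diameter by a shortest geodesic, of length $\ell$. This curve has curvature at most 1 in $\mathbb R^n$, and is perpendicular to the diameter at both ends. Hence
$$D\le\int_0^\ell\sin\big(\min(s,\ell-s,\pi/2)\big)\,ds\le\max(2,\ \ell-\pi+2).$$
So $\ell>\pi+0.8$, and the closed intrinsic balls of radius $\pi/2+0.4$ about the two ends are disjoint. As $\Gamma$ is connected, one of them has area less than $|\Gamma|/2$. Apply Lemma 7 to its centre, with $a=0$ and $\mu=1$. ∎

The next lemma is due to Qiu [Q1] for $n=3$, and rests on an inequality of Petrunin [Pe]. The argument works in all dimensions.

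**Lemma 9.** If $\Gamma\subset B(0,2)$, then the region enclosed by $\Gamma$ contains the origin and contains an open unit ball.

*Proof.* Consider the upward gradient flow $\dot x=x^T$ of $|x|^2/2$ on $\Gamma$. Along it, $|x|^2/2$ has derivative $|x^T|^2$, and $x\cdot\nu$ has derivative $x^T\cdot Sx^T$. So $u=|x|^2/2-|x\cdot\nu|$ is nondecreasing.

A trajectory starting at $x\ne0$ accumulates at a nonzero critical point $y$, where $u(y)=|y|^2/2-|y|<0$. The nonzero critical points form a compact set, since the origin is an isolated critical point if it lies on $\Gamma$. Thus $u$ is bounded above by a negative constant on $\Gamma\setminus\{0\}$. It follows that $0\notin\Gamma$ and, by connectedness, that
$$2\,x\cdot\nu>|x|^2\quad\text{on }\Gamma.$$

Every ray from the origin can therefore cross $\Gamma$ only outwards. So $\Gamma$ encloses the origin and is a radial graph. The radial parametrization $S^{n-1}\to\Gamma$ has derivative of norm at most $|x|^2/(x\cdot\nu)<2$. Hence
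$$\angle(\nu(x),\nu(x'))\le2\angle(x,x')\qquad(x,x'\in\Gamma). \tag{10}$$

Let $x_0\in\Gamma$ be farthest from the origin, put $o=x_0/2$, and let $x\in\Gamma$ be nearest to $o$. Suppose $|x-o|<|o|$. In the triangle $0,o,x$, the angle at $x$ then exceeds the angle at $0$. The exterior angle at $o$ equals $\angle(\nu(x_0),\nu(x))$, so this exceeds $2\angle(x_0,x)$, contradicting (10).

So the inradius is at least $|x_0|/2$. Now translate $\Gamma$ within $B(0,2)$ so that $|x_0|\to2$. ∎

## 6. Proofs of Theorems A and B

Theorem A is immediate if $\Omega$ contains a unit ball. So let $\Omega$ be as in Sections 2–4.

### The common estimate

Suppose first that $\alpha(x(v))<0.3$ for a set of directions $v$ of measure at least $|S^{n-1}|/10$. Then (5) and Lemma 6(2) give
$$|\Omega|\ge0.007\cdot1.01^k\,\omega_n.$$
By (1), $\omega_{n-1}\le\sqrt{(n+1)/(2\pi)}\,\omega_n$. So all the lower bounds in Theorems A and B hold in this case.

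We may therefore assume that $\alpha(x(v))\ge0.3$ for at least nine tenths of the directions. Put $w(\beta)=\cos^{-k}(\beta-\delta)$. By (6) and Lemma 6(1),
$$\int_{\Sigma\cap\{\alpha\ge0.3\}}w(\alpha)\ge0.9\,r_0\cdot1.0006^k\,|S^{n-1}|. \tag{11}$$

Let $M(\beta)=V(\pi/2+\delta-\beta)$. For each component $\Gamma$ of $\Sigma$, define
$$N_\Gamma(\beta)=|\Gamma\cap\{\alpha\ge\beta\}|,\qquad\mu_\Gamma=\max_{0.3\le\beta\le\pi/3}\frac{N_\Gamma(\beta)}{M(\beta)}.$$
The maximum exists because $N_\Gamma$ is upper semicontinuous.

On $[0.3,\pi/2+\delta)$ we have $N_\Gamma\le\mu_\Gamma M$ and $-wM'=|S^k|$, and $w$ is positive and increasing. The layer-cake formula gives
$$\int_{\Gamma\cap\{\alpha\ge0.3\}}w(\alpha)\le\mu_\Gamma\int_{0.3}^{\pi/2+\delta}(-wM')\,d\beta\le1.281\,\mu_\Gamma|S^k|.$$
Combining this with (11) and (1),
$$\sum_\Gamma\mu_\Gamma\ge\frac{0.27\cdot1.0006^k}{\sqrt{k+1}}\ge0.015. \tag{12}$$
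For the last step, use $e^{\lambda x}/\sqrt x\ge\sqrt{2e\lambda}$ with $\lambda=\log1.0006$ and $x=k+1$.

By Lemma 3, the $s$-neighbourhood of $\Gamma\cap\{\alpha\ge\beta\}$ lies in $\{\alpha\ge\beta-s\}$. Apply Lemma 7 at a level where $\mu_\Gamma$ is attained. With $\bar\mu_\Gamma=\min(\mu_\Gamma,1)$, we obtain
$$N_\Gamma(\beta)\ge\min\big(\bar\mu_\Gamma M(\beta),\ |\Gamma|/2\big)\qquad(0\le\beta\le0.3). \tag{13}$$
Convexity of $V$ gives
$$M(\beta)\ge|S^k|\,(W_k+\delta-\beta). \tag{14}$$

Finally, $\det(I-tS)\ge(1-t)^{n-1}$ and $c=\sec\alpha-1\ge\alpha^2/2$. Integrating in normal coordinates,
$$|\Omega|\ge\int_\Sigma\frac{1-(1-c)^n}{n}\ge\int_\Sigma\frac{1-e^{-n\alpha^2/2}}n=\sum_\Gamma\int_0^\infty\beta e^{-n\beta^2/2}N_\Gamma(\beta)\,d\beta. \tag{15}$$

### Proof of Theorem A

*Part 1.* Let $\beta_1=1/(2\sqrt n)<0.3$. By (1) and (14),
$$M(\beta_1)\ge\tfrac12|S^{n-1}|\Big(1-\frac1{\sqrt{2\pi}}\Big)\ge0.3\,|S^{n-1}|.$$
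By (13) and Lemma 8, $N_\Gamma(\beta_1)\ge0.3\,\bar\mu_\Gamma|S^{n-1}|$. Then (15) gives
$$|\Omega|\ge0.3\,(1-e^{-1/8})\,\omega_n\sum_\Gamma\bar\mu_\Gamma\ge0.035\,\omega_n\sum_\Gamma\bar\mu_\Gamma. \tag{16}$$
By (12), this exceeds $\omega_n/2000$. Note that (16) did not use connectedness of $\Sigma$.

*Part 2.* Now $\Sigma$ is connected and $n\ge65000$. The middle expression in (12) exceeds 1, so $\bar\mu_\Sigma=1$. By Lemma 9, $\Sigma$ lies in no open ball of radius 2. Lemma 8 and (13) then give $N_\Sigma\ge M$ on $[0,0.3]$.

The right side of (14) is negative for $\beta>0.3$, so it bounds $N_\Sigma(\beta)$ from below for all $\beta\geq0$. By (15),
$$|\Omega|\ge|S^k|\int_0^\infty\beta e^{-n\beta^2/2}(W_k+\delta-\beta)\,d\beta=\frac{|S^k|}n\Big(W_k+\delta-\sqrt{\frac\pi{2n}}\Big).$$
We have $W_k\ge\sqrt{\pi/(2n)}$ and $|S^k|=(n-1)\omega_{n-1}$. Therefore
$$|\Omega|\ge\frac{n-1}{100\,n}\,\omega_{n-1}\ge\frac{\omega_{n-1}}{101}.$$
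To conclude, use $\omega_{n-1}\ge\sqrt{n/(2\pi)}\,\omega_n$ and $101\sqrt{2\pi}<254<\sqrt{65000}$. ∎

### Proof of Theorem B

*Lower bound.* If every $\mu_\Gamma\le1$, then (12) and (16) give $|\Omega|\ge0.009\cdot1.0006^k\,\omega_n/\sqrt n$. This is at least an absolute constant times $\omega_{n-1}$. Otherwise, fix a component $\Gamma$ with $\mu_\Gamma>1$.

If $|\Gamma|\ge2V(\pi/2+\delta/4)$, then (13) gives $N_\Gamma(\delta/2)\ge\delta|S^k|/4$. By (15),
$$|\Omega|\ge\big(1-e^{-n\delta^2/8}\big)\frac{\delta(n-1)}{4n}\,\omega_{n-1},$$
which suffices.

Suppose instead that $|\Gamma|<2V(\pi/2+\delta/4)$. By Lemma 8, $\Gamma$ lies in an open ball of radius 2. We claim that $\Gamma$ is not the outer boundary of $\Omega$. If it were and $\Omega$ had no holes, Lemma 9 would give a unit ball in $\Omega$. If it were and $\Omega$ had at least two holes, Lemma 9 would put the centre of the ball in both holes. The case of one hole is excluded by hypothesis. So $\Gamma$ bounds a hole.

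Let $A=\Gamma\cap\{\alpha\ge\delta\}$ and $A'=\Gamma\cap\{\alpha\le\delta/2\}$. By (13), $|A|\ge V(\pi/2)$. Choose $0\le s<\delta/4$ with $V(\pi/2+s)\ge|\Gamma|/2$. By Lemma 3, the closed sets $A_s$ and $A'_s$ are disjoint. If $|A'|\ge V(\pi/2)$, Lemma 7 would give each of them area at least $|\Gamma|/2$, which is impossible in a connected manifold. Hence $|A'|<|S^{n-1}|/2$.

The set where $\Gamma$ touches the boundary of its convex hull has surjective Gauss map, so its area is at least $|S^{n-1}|$. On this set $S\le0$, because $\nu$ points into the hole, and so $\det(I-tS)\ge1$. Outside $A'$ we have $c\ge\delta^2/8$. Therefore
$$|\Omega|\ge\frac{\delta^2}{16}|S^{n-1}|\ge\frac{\delta^2}{16}\,\omega_{n-1}.$$

*Upper bound.* Take the $(1+\varepsilon)$-neighbourhood of a segment of length $2+2\varepsilon$, and smooth its boundary slightly. Remove the closed unit balls centred at the two endpoints of the segment. The result is admissible, has three boundary components, and contains no unit ball when $\varepsilon$ is small. Its volume tends to $2\omega_{n-1}-\omega_n$ as $\varepsilon\to0$. ∎

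## 7. Proof of Theorem C

We rotate, in one more dimension, the profile of the Petrunin–Matveev belt used in [Bo, Q2]. Write points of $\mathbb R^4$ as $(u,z)\in\mathbb R^3\times\mathbb R$, and put $\rho=|u|$.

In the $(\rho,z)$ half-plane, let $T$ be the closed curvilinear triangle between the mutually tangent unit circles centred at $(2,1)$, $(2,-1)$ and $(2-\sqrt3,0)$. Its cusps are $(2,0)$ and $(2-\frac{\sqrt3}2,\pm\frac12)$. Attach three $C^1$ curves to the cusps.

* From the upper cusp, follow the circle centred at $(2,1)$ through $(1,1)$ to $(2,2)$. Continue horizontally to $(20,2)$, along a semicircle to $(20,4)$, and horizontally back to the axis.
* From the lower cusp, take the mirror image of this curve.
* From $(2,0)$, go horizontally to $(20,0)$, along a semicircle to $(20,6)$, and horizontally back to the axis.

Rotating this figure about the $z$-axis gives a solid ring with three walls of zero thickness. Its complement has three components. Over the region $3<\rho<19$, one component contains both slabs $2<|z|<4$, the second contains the slab $0<z<2$, and the third contains the slab $-2<z<0$.

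We join these components by two tunnels, as in Lagunov's construction. Choose $u_+$ with $|u_+|=10$, and put $u_-=-u_+$. For each sign, remove the discs $|u-u_\pm|<2$ from the walls $z=0$ and $z=\pm2$, and insert the tube
$$\{(|u-u_\pm|-2)^2+(z\mp1)^2=1,\quad|u-u_\pm|\le2\}.$$
The upper tunnel joins the first component to the third, and the lower tunnel joins the first to the second. The resulting compact set $Z$ is connected and has connected complement.

All profile arcs have radius at least 1. Every non-horizontal piece is at distance at least 1 from its axis of rotation. So all pieces have principal curvatures in $[-1,1]$. Seen from the complement of $Z$, they join in a $C^1$ manner.

For small $\varepsilon$, the $\varepsilon$-neighbourhood of $Z$ therefore has a $C^{1,1}$ boundary, made of parallel pieces, with curvatures at most $1/(1-\varepsilon)$ in absolute value. This boundary is connected, since the neighbourhood and its complement both are. Mollifying its signed distance function gives a smooth hypersurface with an arbitrarily small increase in the curvature bound. Dilating by a factor $1+O(\varepsilon)$ then gives admissible domains with connected boundary, whose volumes tend to $|Z|$.

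The triangle $T$ has area $\sqrt3-\pi/2$. Its centroid has $\rho=2-1/\sqrt3$, and $T$ lies within distance $1/\sqrt3$ of the centroid. Hence
$$|Z|=4\pi\int_T\rho^2\le4\pi\Big(\sqrt3-\frac\pi2\Big)\Big[\Big(2-\frac1{\sqrt3}\Big)^2+\frac13\Big]<4.78<\frac{\pi^2}2=\omega_4.\qquad∎$$
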